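# Homological stability for the moduli spaces of connected sums $N^{\# n}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N$ be any closed simply connected smooth manifold of dimension at least $5$. We prove that the classifying spaces $B\mathrm{Diff}(N^{\#n}\text{ rel a disc})$ satisfy rational homological stability. For $N=S^p\times S^q$ with any $2\le p<q$, and for complex and quaternionic projective spaces, we prove integral stability. Along the way we obtain representation stability for the twisted rational homology of every $S_n$-invariant sequence of arithmetic groups $\Gamma_n\le GL(V^n)$.

## 1 Introduction

**Notation:** Throughout, $N$ is a closed, oriented, simply connected smooth manifold of dimension $d\ge5$, and $N_n$ is the complement of an open disc in $N^{\#n}$. We write $\mathrm{Diff}_\partial(N_n)$ for the group of diffeomorphisms that are the identity near the boundary, and $G_n=\pi_0\mathrm{Diff}_\partial(N_n)$. Extension by the identity gives the *stabilization map*
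$$s_n\colon B\mathrm{Diff}_\partial(N_n)\to B\mathrm{Diff}_\partial(N_{n+1}).$$

The cohomology of $B\mathrm{Diff}_\partial(N_n)$ is the ring of characteristic classes of smooth $N_n$-bundles with trivialized boundary. We ask for which $N$ it becomes independent of $n$ in each degree.

### Stability under connected sum

For surfaces, stability is Harer's theorem [Ha]. In dimension $3$, Hatcher–Wahl [HW] treat mapping class groups for general summands, and Lam [La] treats diffeomorphism groups. In dimension $4$, integral stability fails [KL].

In higher dimensions, stability has been proved for particular summands:

- $S^p\times S^p$, by Galatius–Randal-Williams [GRW];
- $S^p\times S^q$ with $p<q<2p-2$, and certain highly connected $(4m+1)$-manifolds, by Perlmutter [P1, P2].

Berglund–Madsen [BM] and Grey [Gr] proved rational analogues for homotopy automorphisms and block diffeomorphisms when $3\le p\le q<2p-1$. All these summands are at least roughly $d/3$-connected. For a general summand, the only stability theorem we know is Tillmann's [Ti], which concerns the subgroup of diffeomorphisms that permute the summands.

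### Main result

Rationally, simple connectivity is enough. The theorem allows twisted coefficients, defined in Section 2.2. Examples are $W_n=\mathbb Q$ and $W_n=H_*(N_n;\mathbb Q)^{\otimes k}$.

**Theorem 1.1.** *Let $N$ be any closed simply connected manifold of dimension $d\ge5$, and let $W$ be a finitely generated coefficient system over $\mathbb Q$. For each $i\ge0$, the map*
$$H_i(B\mathrm{Diff}_\partial(N_n);W_n)\to H_i(B\mathrm{Diff}_\partial(N_{n+1});W_{n+1})$$
*is an isomorphism for all large $n$.*

### Integral stability

**Theorem 1.2.** *Let $N$ be $S^p\times S^q$ with $2\le p<q$, or $\mathbb CP^m$ with $m\ge3$, or $\mathbb HP^m$ with $m\ge2$. Then Theorem 1.1 holds for finitely generated coefficient systems over $\mathbb Z$. In particular $H_i(B\mathrm{Diff}_\partial(N_n);\mathbb Z)$ stabilizes.*

For the manifolds $N_n$ this removes Perlmutter's condition $q<2p-2$. It includes $S^2\times S^3$ and $S^3\times S^4$.

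**Remark:** Our proofs use Noetherianity and give no explicit stable range. The theorems of [GRW, P1] give linear ranges, and also allow other initial manifolds. We do not know whether Theorem 1.1 holds over $\mathbb Z$ for every $N$.

### Homotopy groups

The group $S_n$ acts on $N_n$ up to isotopy. Lindell–Saleh [LS] proved representation stability for the rational homotopy groups of the homotopy automorphisms of $N_n$. We need, and prove, a version for diffeomorphisms.

**Theorem 1.3.** *Let $k\ge2$. For large $n$, the FI-module $\pi_kB\mathrm{Diff}_\partial(N_n)$ has a constant submodule, with trivial $G_n$-action, whose quotient is finitely generated. If $d$ is even, the whole FI-module is finitely generated, so its rationalization is uniformly representation stable.*

### Outline of the proof of Theorem 1.1

The plan comes from Jiménez Rolland's work on $\mathcal M_g^n$ [JR], which builds on Church [Ch]. She shows that the cohomology of a fixed group of type $FP_\infty$, with representation stable coefficients, is representation stable. She then carries this through a spectral sequence and extracts classical stability from the $S_n$-action.

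We apply this plan to the Postnikov tower of $B\mathrm{Diff}_\partial(N_n)$. Theorem 1.3 controls the fibers. The base is $BG_n$, so now the group changes together with the coefficients. Moreover, for general $N$ we have no description of $G_n$, beyond Sullivan's theorem that it acts on homology through an arithmetic group. The following extension of [JR, Theorem 1.7] shows that this suffices.

**Theorem 1.4 (Changing groups and coefficients).** *Let $V$ be a finite dimensional $\mathbb Q$-vector space. Let $\Gamma_n\le GL(V^n)$ be subgroups normalized by $S_n$, with $\Gamma_n\times1\le\Gamma_{n+1}$, each arithmetic in its Zariski closure. Let $W$ be a $\Gamma$-module over $\mathbb Q$ that is finitely generated as an FI-module. Then $n\mapsto H_i(\Gamma_n;W_n)$ is a finitely generated FI-module for every $i$.*

Several other ideas are borrowed. Reducing to twisted stability for an arithmetic group is the strategy of [BM, Gr]. Serre class arguments in the embedding calculus tower come from Kupers [Ku] and Bustamante–Krannich–Kupers [BKK], and our treatment of $2$-handles is in the spirit of Krannich–Kupers [KK]. Kupers–Miller [KM] passed representation stability between homotopy and homology. The case division in Section 4 is suggested by the theory of finitary Lie algebras [BS], although we do not use that classification.

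## 2 Preliminaries

### 2.1 FI-modules

Let FI be the category of finite sets and injections, and let $R$ be $\mathbb Z$, $\mathbb Q$ or $\mathbb R$. An *FI-module* is a functor $W$ from FI to $R$-modules. Its value on $[n]=\{1,\dots,n\}$ is $W_n$.

We ignore finitely many $n$ throughout. Thus FI-objects need only be defined for large $n$, and "finitely generated" refers to the truncation to large $n$.

**Proposition 2.1** ([CEF, CEFN]).

(a) *Finitely generated FI-modules are closed under submodules, quotients, extensions and tensor products.*

(b) *If $W$ is finitely generated, then $W_n\to W_{n+1}$ is injective for large $n$. If also each $S_n$ acts trivially, it is bijective for large $n$.*

(c) *Over $\mathbb Q$ or $\mathbb R$, a finitely generated $W$ is uniformly representation stable, and $\dim W_n$ is eventually a polynomial.*

In case (c), the number of irreducible constituents of $W_n$ is eventually a constant $\ell(W)$. This number is additive in exact sequences. As usual, $V(\lambda)_n$ is the irreducible representation of $S_n$ with partition $(n-|\lambda|,\lambda)$.

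### 2.2 FI-groups and coefficient systems

An *FI-group* is a functor $\Gamma$ from FI to groups. A *$\Gamma$-module* is an FI-module $W$ with actions of $\Gamma_n$ on $W_n$ such that $f_*(\gamma w)=f_*(\gamma)f_*(w)$ for all injections $f$. We call it finitely generated if it is so as an FI-module. The groups $H_i(\Gamma_n;W_n)$ form an FI-module $H_i(\Gamma;W)$.

Model $N_n$ as the box $[0,n]\times I^{d-1}$, with a small round ball in each unit cube replaced by $N\smallsetminus\mathrm{int}\,D^d$. Stacking boxes gives $N_m\natural N_n=N_{m+n}$. Ordered configuration spaces of the box are simply connected, so moving the balls defines a homomorphism $S_n\to G_n$.

A permutation fixing $[m]$ pointwise is represented by a diffeomorphism supported in the last $n-m$ cubes. Hence an injection $[m]\to[n]$ determines an isotopy class of embeddings $N_m\to N_n$: include, and then apply any permutation extending the injection. The embedding onto the last $m$ cubes corresponds to $j\mapsto j+n-m$. This makes $G$ an FI-group (compare [LS]).

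More generally, let $X$ be a $d$-manifold with a chosen boundary disc, and form $X\natural N_n$ by gluing this disc to $0\times I^{d-1}$. The embeddings and isotopies above extend by the identity on $X$. So the homotopy groups of any pointed space depending continuously and functorially on $X\natural N_n$ are FI-groups. Natural fiber sequences give exact sequences of FI-groups.

A *coefficient system* is a sequence of $R[G_n]$-modules $W_n$, with equivariant maps $W_n\to W_{n+1}$, such that $1\times G_k$ acts trivially on the image of $W_n$ in $W_{n+k}$ (see [RW]). Through $S_n\to G_n$ it is a $G$-module. The groups $\pi_kB\mathrm{Diff}_\partial(N_n)$, for fixed $k\ge2$, form a coefficient system.

### 2.3 On the homology of FI-groups

**Definition.** An FI-group $\Gamma$ is *tame over $R$* if $H_i(\Gamma;W)$ is finitely generated for all $i$ and all finitely generated $\Gamma$-modules $W$ over $R$. It is *FI-polycyclic* if it has a finite subnormal series of FI-subgroups whose factors are finitely generated FI-modules over $\mathbb Z$.

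By Proposition 2.1(a), FI-polycyclic groups are closed under FI-subgroups, quotients and extensions. The abelian ones are the finitely generated FI-modules.

**Lemma 2.2.**

(a) *An extension of tame FI-groups is tame.*

(b) *If $\Gamma'\le\Gamma$ is tame over $\mathbb Q$ and each $[\Gamma_n:\Gamma_n']$ is finite, then $\Gamma$ is tame over $\mathbb Q$. In particular finite FI-groups are tame over $\mathbb Q$.*

(c) *If $\Lambda$ is a group of type $F_\infty$, then $n\mapsto\Lambda^n$ is tame.*

(d) *FI-polycyclic groups are tame.*

(e) *If $A$ and $W$ are finitely generated FI-modules, over $\mathbb Z$ and $R$ respectively, then so is $H_i(K(A,k);W)$ for $k\ge2$.*

*Proof.* Part (a) follows from the Hochschild–Serre spectral sequence and Proposition 2.1(a). In (b), transfer shows that $H_i(\Gamma';W)\to H_i(\Gamma;W)$ is onto.

For (c), choose a $K(\Lambda,1)$-complex $Z$ with one vertex and finite skeleta. The twisted cellular chains of $Z^n$ in degree $i$ form the finitely generated FI-module $C_i(Z^n)\otimes W_n$.

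For (d), it suffices by (a) to treat a finitely generated FI-module $A$ over $\mathbb Z$. Suppose first that $A$ is a free FI-module. Then each $A_n$ has a basis, and injections carry bases into bases. The Koszul complex $\bigwedge^*A_n\otimes W_n$, whose differential is defined using this basis, is therefore a complex of finitely generated FI-modules. It computes $H_*(A;W)$.

A general $A$ has a resolution by finitely generated free FI-modules. Let $P_\bullet$ be the corresponding simplicial FI-module. Then $|BP_\bullet|\simeq BA$, and the spectral sequence $E^1_{pq}=H_q(P_p;W)\Rightarrow H_{p+q}(A;W)$ proves (d). Shifting the resolution by $k-1$ gives $|BP_\bullet|\simeq K(A,k)$, which proves (e). ∎

We use standard facts on arithmetic groups freely [Se]. They are of type $F_\infty$. Their intersections with $\mathbb Q$-subgroups, and their images under surjective $\mathbb Q$-morphisms, are arithmetic.

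## 3 The action of $G_n$ on homology

Put $V=\widetilde H_*(N_1;\mathbb Q)$, so that $\widetilde H_*(N_n;\mathbb Q)=V^n$. Let $\overline G_n$ be the image of $G_n$ in $GL(V^n)$. The next statement is essentially in [Su, Section 13].

**Proposition 3.1.** *The groups $\overline G_n$ satisfy the hypotheses of Theorem 1.4.*

*Proof.* Only arithmeticity needs proof. Let $M=N^{\#n}$. By [Su, Theorem 10.3], the homotopy automorphisms of $M$ have arithmetic image in the linear algebraic group of rational homotopy automorphisms, which acts algebraically on homology. So the subgroup $E\le\pi_0\mathrm{hAut}(M)$ fixing the orientation and the rational Pontryagin classes has arithmetic image in $GL(V^n)$.

By the surgery exact sequence, an element of the smooth structure set of $M$ is determined up to finite ambiguity by its rational Pontryagin classes. Hence the $E$-orbit of the identity is finite. Its stabilizer consists of the classes of orientation-preserving diffeomorphisms, and these can be isotoped to fix a disc. So the image of $G_n$ has finite index in $E$. ∎

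In two cases we can identify $\overline G_n$.

**Example 3.2.** Let $N=S^p\times S^q$ with $2\le p<q$. By duality, the action on $H_p(N_n;\mathbb Z)=\mathbb Z^n$ determines the action on $H_q$. The manifold $N^{\#n}$ bounds $\natural^n(S^p\times D^{q+1})$. Handle slides, permutations, and simultaneous reflections of both factors of a summand realize generators of $GL_n(\mathbb Z)$. Thus $\overline G_n=GL_n(\mathbb Z)$.

**Example 3.3.** Let $N=\mathbb CP^m$ or $\mathbb HP^m$. The cohomology ring of $N^{\#n}$ is generated by its lowest positive degree $\mathbb Z^n$, on which $G_n$ preserves the form $\sum a_i^m$. An automorphism of this form is a signed permutation. For $m=2$ this is because it permutes the shortest vectors. For $m\ge3$ it permutes, up to sign, the linear factors of the Hessian determinant. Thus $S_n\le\overline G_n\le\{\pm1\}^n\rtimes S_n$.

## 4 Representation stability for $H_*(\Gamma_n;W_n)$

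We prove Theorem 1.4 for a class of FI-groups suited to induction.

**Definition.** An FI-group $\Gamma$ is *arithmetic* if it is an FI-subgroup of $H(\mathbb Q)$, where:

- $H$ is a functor from FI to linear algebraic $\mathbb Q$-groups;
- each $\Gamma_n$ is arithmetic in $H_n$;
- the FI-Lie algebra $\mathfrak h$ of $H$ is a subquotient of $n\mapsto\mathfrak{gl}(V^n)$, for some finite dimensional $V$.

Such an $\mathfrak h$ inherits three properties from $\mathfrak{gl}(V^n)$, the last one by Levi's theorem.

- **(L1)** It is finitely generated, and its constituents are among $V(0)_n$, $V(1)_n$, $V(2)_n$, $V(1,1)_n$. In particular $\dim\mathfrak h_{n+1}-\dim\mathfrak h_n=O(n)$.
- **(L2)** For disjoint $S,T\subset[n]$, the images of $\mathfrak h_S$ and $\mathfrak h_T$ in $\mathfrak h_n$ commute.
- **(L3)** The maximal semisimple quotient of $\mathfrak h_n\otimes\mathbb C$ has rank at most $n\dim V$.

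We call $V(2)_n$ and $V(1,1)_n$ *quadratic*. They have dimension at least $n(n-3)/2$.

For large $n$ we regard $\mathfrak h_n$ as a subalgebra of $\mathfrak h_\infty=\operatorname{colim}\mathfrak h_n$, on which $S_\infty=\bigcup S_n$ acts. We call $\mathfrak h$ *simple* if $[\mathfrak h,\mathfrak h]=\mathfrak h\ne0$ and no FI-ideal $\mathfrak a$ has $0<\ell(\mathfrak a)<\ell(\mathfrak h)$. Then $\mathfrak h_\infty$ has no proper nonzero $S_\infty$-invariant ideal.

In Sections 4.1–4.3, $\Gamma$ is arithmetic, each $H_n$ is connected, and $\Gamma_n$ is Zariski dense in $H_n$.

### 4.1 Abelian groups and powers

**Lemma 4.1.** *If $H$ is abelian, then $\Gamma$ is tame over $\mathbb Q$.*

*Proof.* The quotient of $H_n(\mathbb R)$ by its maximal compact subgroup is a vector space, naturally a quotient of $\mathfrak h_n\otimes\mathbb R$. The group $\Gamma_n$ maps to it with finite kernel and discrete image. So $\Gamma\otimes\mathbb R$ is a subquotient of $\mathfrak h\otimes\mathbb R$, and is finitely generated. Therefore finitely many elements generate an FI-submodule of $\Gamma$ of finite index in each $\Gamma_n$. Apply Lemma 2.2(b) and (d). ∎

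**Lemma 4.2.** *If $\mathfrak h$ is simple and has no quadratic constituent, then $\Gamma$ is tame over $\mathbb Q$.*

*Proof.* Say that $x\in\mathfrak h_\infty$ is *supported* on a finite set $S$ if it is fixed by all permutations fixing $S$ pointwise. Such an $x$ lies in some $\mathfrak h_{S\cup S'}$, and $S'$ can be moved arbitrarily far away. By (L2), elements with disjoint supports commute. Let $\mathfrak s_i$ be the subalgebra of elements supported on $\{i\}$. We claim that $\mathfrak h_\infty=\sum\mathfrak s_i$.

For disjoint transpositions $\tau,\tau'$, the operator $(1-\tau)(1-\tau')$ kills $V(0)_n$ and $V(1)_n$, hence kills $\mathfrak h_\infty$. So $(1-(a\,b))x$ is always supported on $\{a,b\}$.

Let $x,y\in\mathfrak h_S$. Choose new indices $i',i''$ for each $i\in S$, and put
$$x_i=(1-(i\,i'))x,\qquad y_i=(1-(i\,i''))y.$$
Let $\pi'=\prod(i\,i')$ and $\pi''=\prod(i\,i'')$. Then $x-\pi'x=\sum x_i$ and $y-\pi''y=\sum y_i$. Discarding brackets of disjointly supported elements gives
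$$[x,y]=[x-\pi'x,\;y-\pi''y]=\sum_{i\in S}[x_i,y_i].$$
The element $z=[x_i,y_i]$ is supported on $\{i,i',i''\}$. For a new index $a$ we have $z-(i'\,a)z=[(1-(i'\,a))x_i,\,y_i]=0$. Likewise $(i''\,a)$ fixes $z$. Hence $z\in\mathfrak s_i$. Since $\mathfrak h$ is perfect, the claim follows.

The $\mathfrak s_i$ commute and $\mathfrak h_\infty$ has no center, so the sum is direct. The algebra $\mathfrak s=\mathfrak s_1$ is finite dimensional because $\mathfrak h$ is finitely generated, and it is simple because $\mathfrak h$ is. Elements of $\mathfrak h_n$ are supported on $[n]$, so $\mathfrak h_n=\mathfrak s^n$ for large $n$.

Let $\mathbf S$ be the adjoint group of $\mathfrak s$. The adjoint action maps $\Gamma$, with finite kernels, onto an FI-group of arithmetic subgroups $\Gamma_n'\le\mathbf S(\mathbb Q)^n$. Fix a large $m$, and let $\Lambda$ be the intersection of $\Gamma'_m$ with the first factor. For $n\ge m$ we have $\Lambda^n\le\Gamma_n'$. The index is finite, since both groups are arithmetic. Apply Lemma 2.2(a)–(c). ∎

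### 4.2 The structure of the remaining groups

In Sections 4.2 and 4.3 we assume that $\mathfrak h$ is simple and has a quadratic constituent.

**Lemma 4.3.** *There is $c>0$ such that, for large $n$, every simple quotient of $\mathfrak h_n\otimes\mathbb C$ is classical of rank at least $cn$. Its kernel is invariant under the alternating group $A_n$.*

*Proof.* The restrictions of $V(0)_{n+1}$ and $V(1)_{n+1}$ to $S_n$ have no quadratic constituent. So the quadratic isotypic parts of the $\mathfrak h_n$ form an FI-submodule. By simplicity they generate $\mathfrak h_n$ as an ideal for large $n$. Hence every nonzero $S_n$-equivariant quotient algebra of $\mathfrak h_n\otimes\mathbb C$ has dimension at least $n(n-3)/2$.

Let $\mathfrak s$ be a simple quotient of rank $r$ whose $S_n$-orbit has $m$ members. Then $m\dim\mathfrak s\ge n(n-3)/2$, while $mr\le n\dim V$ by (L3). Since $\dim\mathfrak s/r\le\max\{2r+1,31\}$, we get $r\ge cn$.

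By (L3) again, the number of simple quotients is bounded. So $A_n$ permutes them trivially for large $n$. ∎

The next lemma excludes sequences such as $SO(n,2)$, to which Borel's theorem would not apply.

**Lemma 4.4.** *For every $t$ and all large $n$, each noncompact simple quotient of $\mathfrak h_n\otimes\mathbb R$ has real rank at least $t$.*

*Proof.* Consider the FI-ideals $\mathfrak r\subset\mathfrak h\otimes\mathbb R$ such that, for large $n$, $\mathfrak r_n$ maps onto every noncompact simple quotient of $\mathfrak h_n\otimes\mathbb R$. Choose one with $\ell(\mathfrak r)$ minimal. Then $\mathfrak r=[\mathfrak r,\mathfrak r]$.

Suppose that for infinitely many $n$ there is a noncompact simple quotient $\mathfrak s(n)$ of real rank less than $t$. Let $B_n$ be the pullback of its Killing form to $\mathfrak r_n$. This form is nonzero, $\mathfrak h_n$-invariant, and $A_n$-invariant by Lemma 4.3.

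*Step 1: for $m$ large and $n\ge tm+2$, the form $B_n$ is negative semidefinite on $\mathfrak r_m$.* Suppose that $x\in\mathfrak r_m$ has $B_n(x,x)>0$. Use even permutations to move $x$ to elements $x_a\in\mathfrak r_{S_a}$, with $S_1,\dots,S_t$ disjoint. These elements commute by (L2). They are also orthogonal, because $x_a\in[\mathfrak r_{S_a},\mathfrak r_{S_a}]$ and $x_b$ centralizes $\mathfrak r_{S_a}$ for $b\neq a$.

Their images therefore span a $t$-dimensional abelian subalgebra of $\mathfrak s(n)$ on which the Killing form is positive definite. On this subalgebra, taking the hyperbolic part of the Jordan decomposition is linear. It is injective, since an element with purely imaginary eigenvalues has nonpositive square for the Killing form. Its image is a $t$-dimensional $\mathbb R$-split toral subalgebra, which is a contradiction.

*Step 2: passing to a limit.* Choose a large $k$ such that $\mathfrak r_k$ generates $\mathfrak r$. Any two translates of $\mathfrak r_k$ lie in a common even translate of $\mathfrak r_{2k}$. Hence $B_n|_{\mathfrak r_{2k}}\ne0$. Moreover, for fixed $m\ge 2k$ and $n\ge m+2$, the form $B_n|_{\mathfrak r_m}$ is a linear function of $B_n|_{\mathfrak r_{2k}}$, and this function does not depend on $n$.

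Rescale by positive constants and pass to a subsequence, so that $B_n|_{\mathfrak r_{2k}}$ has a nonzero limit. The $B_n$ then converge to a nonzero form $B$ on $\mathfrak r_\infty$. It is negative semidefinite and $\mathfrak h_\infty$-invariant. It is also $S_\infty$-invariant, since on each $\mathfrak r_m$ any permutation agrees with an even one.

The radical of $B$ defines an FI-ideal $\mathfrak r'\subset\mathfrak r$ of $\mathfrak h\otimes\mathbb R$ with $\ell(\mathfrak r')<\ell(\mathfrak r)$. Each $\mathfrak r_n/\mathfrak r_n'$ has a definite invariant form, so it has no noncompact simple quotient. Thus the ideal $\mathfrak r'_n$ has nonzero image in every noncompact simple quotient of $\mathfrak h_n\otimes\mathbb R$, and so maps onto it. This contradicts minimality. ∎

Since $\mathfrak h_n$ is perfect, it is the Lie algebra of a simply connected algebraic $\mathbb Q$-group $\widetilde H_n=U_n\rtimes L_n$, with $U_n$ unipotent and $L_n$ semisimple. The group $\widetilde H_n$ is functorial in $\mathfrak h_n$, the map $\widetilde H_n\to H_n$ is an isogeny, and $\widetilde H_n(\mathbb R)$ is connected.

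**Lemma 4.5.** *For each $j$, the singular homology $H_j^{\mathrm{top}}(\widetilde H_n(\mathbb R);\mathbb R)$ is a finitely generated FI-module.*

*Proof.* We show that $\widetilde H_n(\mathbb R)\to\widetilde H_{n+1}(\mathbb R)$ induces an isomorphism on $H_j^{\mathrm{top}}$ for large $n$. Choose nested Levi subalgebras $\mathfrak l\subset\mathfrak l'$ of $\mathfrak h_n\subset\mathfrak h_{n+1}$. Up to homotopy, our map is the corresponding map of Levi subgroups. We first describe it over $\mathbb C$.

Let $\mathfrak s'$ be a simple factor of $\mathfrak l'$, with defining representation $E$. By Lemma 4.3 and (L3), $m=\dim E$ is comparable to $n$. By (L1), the image of $\mathfrak h_n$ in $\mathfrak s'$ has codimension $O(n)$.

The stabilizer in $\mathfrak s'$ of a $k$-dimensional subspace of $E$ has codimension at least $\min\{k,m-k\}(m-2)/4$. Indeed, by duality we may take $k\le m/2$, and then the orbit of the subspace has dimension at least $k(m-k)-k(k+1)/2$. So every $\mathfrak h_n$-invariant subspace of $E$ has bounded dimension or bounded codimension. Hence $E$ has one composition factor of dimension $m-O(1)$.

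As $\mathfrak h_n$ is perfect, its radical kills all composition factors. The image of the radical in $\mathfrak s'$ therefore has dimension $O(n)$. By Lemma 4.3, for large $n$, an irreducible $\mathfrak l$-module of dimension $O(n)$ is trivial or is, up to duality, the defining representation of a single factor. So $E|_{\mathfrak l}$ is the sum of such a representation of one factor $\mathfrak s$ and a trivial module of bounded dimension. Also $\dim\mathfrak s=\dim\mathfrak s'-O(n)$.

If $\mathfrak s'$ is special linear, then so is $\mathfrak s$, by dimension. Otherwise the invariant form on $E$ is nondegenerate on the large summand. In either case $\mathfrak s\subset\mathfrak s'$ is a block inclusion between algebras of the same kind: $\mathfrak{sl}$, $\mathfrak{so}$ or $\mathfrak{sp}$.

The assignment $\mathfrak s'\mapsto\mathfrak s$ is surjective, because $\mathfrak l\to\mathfrak l'$ is injective. It is injective, since otherwise the image of $\mathfrak h_n$ in a product of two factors would have codimension of order $n^2$. It commutes with complex conjugation.

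Over $\mathbb R$, the inclusion $\mathfrak l\subset\mathfrak l'$ is therefore a product of block inclusions. Each lies within one of the families
$$\mathfrak{sl}_m(\mathbb R),\ \mathfrak{sl}_m(\mathbb C),\ \mathfrak{sl}_m(\mathbb H),\ \mathfrak{sp}_{2m}(\mathbb R),\ \mathfrak{sp}_{2m}(\mathbb C),\ \mathfrak{so}_m(\mathbb C),\ \mathfrak{so}^*(2m),\ \mathfrak{so}(p,q),\ \mathfrak{su}(p,q),\ \mathfrak{sp}(p,q),$$
and increases the parameters by $O(1)$. By Lemmas 4.3 and 4.4, all parameters tend to infinity with $n$, except that $q$ may be $0$ on both sides. On maximal compact subgroups we thus have, up to finite covers, standard inclusions whose connectivity tends to infinity. ∎

### 4.3 Comparison with continuous cohomology

We use two classical results. Let $L$ be a simply connected, almost $\mathbb Q$-simple group with $L(\mathbb R)$ noncompact. Let $t$ be the least real rank of a noncompact simple factor of $L(\mathbb R)$, and let $\Delta\le L(\mathbb Q)$ be torsion-free and arithmetic.

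**Superrigidity** [Ma, Chapter VIII]. *If $t\ge2$, every finite dimensional representation of $\Delta$ over $\mathbb Q$ agrees, on a subgroup of finite index, with an algebraic representation of $L$.*

**Borel's theorem** ([B1], [B2, Theorem 4.4]; see also [Ts]). *There is a function $m(t)\to\infty$ such that, for every algebraic representation $F$, the restriction $H^j_c(L(\mathbb R);F)\to H^j(\Delta;F)$ is bijective for $j\le\min\{m(t),c(L,F)\}$.*

To define $c(L,F)$, let $\mathfrak n$ be the nilradical of a minimal $\mathbb Q$-parabolic and $\rho$ the half sum of its weights. Then $c(L,F)\ge q$ if $\rho+\mu$ has positive coefficients in the simple $\mathbb Q$-roots for every weight $\mu$ of $\bigwedge^j\mathfrak n^*\otimes F$ with $j\le q$.

Compact factors occur only when $L$ is anisotropic. In that case $c(L,F)=\infty$ and $\Delta$ is dense in the compact factors. The theorem is then Matsushima's formula together with vanishing below the real rank [BW, VII.6.1 and V.3.3].

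**Proposition 4.6.** *If $\mathfrak h$ is simple and has a quadratic constituent, then $\Gamma$ is tame over $\mathbb Q$.*

*Proof.* Let $W$ be a finitely generated $\Gamma$-module. Let $\Delta=\Delta_U\rtimes\Delta_L$ range over the torsion-free arithmetic subgroups of $\widetilde H_n$ that map into $\Gamma_n$, with $\Delta_L$ a product over the $\mathbb Q$-simple factors of $L_n$. These are cofinal among arithmetic subgroups, and they are Zariski dense. In particular no $\mathbb Q$-simple factor is compact over $\mathbb R$. By Lemma 4.4, the two results above apply to each factor, with $t\to\infty$.

*Step 1: $W$ is a module over $\widetilde H$.* After shrinking $\Delta_L$, its action on $W_n$ extends to $L_n$. After shrinking $\Delta_U$, the Zariski closure of its image in $GL(W_n)$ is connected and nilpotent. So this closure is the product of a torus and a unipotent group.

The connected group $L_n$ normalizes the torus, hence centralizes it. The map from $\Delta_U$ to the torus thus factors through the coinvariants $(\Delta_U^{\mathrm{ab}})_{\Delta_L}$. These are finite, because $\widetilde H_n$ is perfect. So the torus is trivial and $\Delta_U$ acts unipotently. By Malcev's theorem its action extends to $U_n$.

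By Zariski density, the two extensions define a representation of $\widetilde H_n$, independent of all choices and compatible with the FI-structure.

*Step 2: reduction to continuous cohomology.* Let $F_n$ be the real dual of $W_n$. For each $q$ we have
$$H^q_c(U_n(\mathbb R);F_n)\cong H^q(\mathfrak u_n;F_n)\cong H^q(\Delta_U;F_n),$$
by the theorems of van Est and Nomizu. For fixed $q$, this algebraic representation $F'$ of $L_n$ has dimension bounded by a polynomial in $n$.

All absolutely simple factors of $L_n$ are classical of rank at least $cn$. By Weyl's dimension formula, the constituents of $F'$ therefore occur in tensor products of a bounded number of defining representations and their duals. So the weights of $F'$ have bounded coefficients in the absolute simple roots. The coefficients of a root are at most $2$ in absolute value, while those of $\rho$ are at least $cn/2$. Restricting to a maximal split torus, we see that Borel's constant $c$ tends to infinity for each $\mathbb Q$-simple factor.

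Apply Borel's theorem and the Künneth formula to $\Delta_L$. Then compare the Hochschild–Serre spectral sequences for $U_n(\mathbb R)\lhd\widetilde H_n(\mathbb R)$ and $\Delta_U\lhd\Delta$. For fixed $i$ and large $n$ we obtain
$$H^i_c(\widetilde H_n(\mathbb R);F_n)\cong\operatorname{colim}_\Delta H^i(\Delta;F_n).$$
By transfer, $H^i(\Gamma_n;F_n)$ injects into the right side. Both maps are natural for injections. Hence $H_i(\Gamma;W)\otimes\mathbb R$ is a quotient of the FI-module $P_i$ given by $(P_i)_n=H^i_c(\widetilde H_n(\mathbb R);F_n)^*$.

*Step 3: $P_i$ is finitely generated.* The dual of the van Est spectral sequence [Gu, Chapter III] is a spectral sequence of FI-modules
$$E^2_{pq}=P_p\otimes H_q^{\mathrm{top}}(\widetilde H(\mathbb R);\mathbb R)\ \Rightarrow\ H_{p+q}(\mathfrak h;W)\otimes\mathbb R.$$
The abutment is finitely generated, because it is the homology of $\bigwedge^*\mathfrak h\otimes W\otimes\mathbb R$.

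Assume that $P_p$ is finitely generated for $p<i$. By Lemma 4.5, so is $E^2_{pq}$ for $p<i$. The quotient $E^2_{i,0}/E^\infty_{i,0}$ has a finite filtration by subquotients of these modules, and $E^\infty_{i,0}$ is a quotient of the abutment. So $P_i=E^2_{i,0}$ is finitely generated. ∎

### 4.4 The proof of Theorem 1.4

**Theorem 4.7.** *Every arithmetic FI-group is tame over $\mathbb Q$. In particular Theorem 1.4 holds.*

*Proof.* We use induction on $\ell(\mathfrak h)$. Replace $H_n$ by the identity component of the Zariski closure of $\Gamma_n$, and $\Gamma_n$ by its intersection with this group. This is functorial, does not increase $\ell$, and is permitted by Lemma 2.2(b).

Suppose that $H$ has a connected normal algebraic FI-subgroup $H'$ with $0<\ell(\mathfrak h')<\ell(\mathfrak h)$. Then $\Gamma\cap H'$ and the image of $\Gamma$ in $H/H'$ are arithmetic FI-groups. Induction and Lemma 2.2(a) finish the proof.

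Otherwise $[H,H]$ is trivial or equal to $H$. In the first case apply Lemma 4.1. In the second case $\mathfrak h$ is simple. Indeed, the algebraic hulls of a nonzero FI-ideal $\mathfrak a$ form a connected normal FI-subgroup, which must be $H$. A Lie algebra and its algebraic hull have the same derived algebra [B3, 7.9]. So $\mathfrak h=[\mathfrak h,\mathfrak h]=[\mathfrak a,\mathfrak a]\subset\mathfrak a$. Now apply Lemma 4.2 or Proposition 4.6. ∎

## 5 Homological stability for $B\mathrm{Diff}_\partial(N_n)$

### 5.1 The geometric ingredients

Besides Theorem 1.4 we need three ingredients.

**(i) Embeddings of discs.** Call a pointed space depending functorially on $X\natural N_n$ *good* if its homotopy groups $\pi_j$, $j\ge1$, are FI-polycyclic. In a fiber sequence with good base, the fiber is good if and only if the total space is. So good spaces are closed under loop spaces and finite homotopy limits.

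**Lemma 5.1.** *Let $X$ be compact and simply connected. Let $D^k\times D^{d-k}\subset X$ be a thickened neat $k$-disc, away from the gluing disc, with $k\le d-3$. Then the space of embeddings $D^k\times D^{d-k}\to X\natural N_n$ that are standard near $\partial D^k\times D^{d-k}$ is good.*

*Proof.* Let $Y_n=X\natural N_n$, and let $Y'_n$ be the complement in $Y_n$ of a fixed finite subset of $\mathrm{int}\,X$. The space $Y'_n$ is simply connected, and its homology groups are finitely generated FI-modules.

Suppose that $\pi_jY'$ is finitely generated for $j<r$. By Lemma 2.2(e) and the Serre spectral sequence, so is the homology of the Postnikov stage $P_{r-1}Y'$. Hence so is $\pi_rY'\cong H_{r+1}(P_{r-1}Y',Y')$. Thus $Y'$ is good. By the Fadell–Neuwirth fibrations, the space $\mathrm{Emb}(S,Y_n)$ is good for each fixed finite set $S\subset \mathrm{int}\,D^k$.

Forgetting the thickening has fiber $\Omega^kO(d-k)$, which is constant and good. So it suffices to treat $\mathrm{Emb}_\partial(D^k,Y_n)$. Embedding calculus [We, GW, GK] gives a tower $T_r$ under this space, natural in $Y_n$, with three properties.

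- The map to $T_r$ is $(r(d-k-2)+1-k)$-connected.
- The space $T_1$ is the space of immersions. It is the $k$-fold loop space of the bundle of $k$-frames of $Y_n$, so it is good.
- For $r\geq 2$, the fiber of $T_r\to T_{r-1}$ is a relative section space, over a pair equivalent to a finite CW pair that does not depend on $Y_n$. The fiber over a configuration $c$ of $r$ points is the total homotopy fiber of the cube $\{\mathrm{Emb}(S,Y_n)\}_{S\subset c}$.

The section space is a finite homotopy limit of good spaces. So every $T_r$ is good. The connectivity in the first property tends to infinity independently of $n$, and the lemma follows. ∎

**(ii) The homotopy groups.** Consider an inclusion $X\subset X'$ of compact $d$-manifolds with the same gluing disc. Call it *mild* if, for all $j\ge1$, the map of FI-modules
$$\pi_j\mathrm{Diff}_\partial(X\natural N_n)\to\pi_j\mathrm{Diff}_\partial(X'\natural N_n)$$
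has finitely generated kernel and cokernel. By Proposition 2.1(a), mild inclusions satisfy the two-out-of-three property.

**Lemma 5.2.** *The inclusion $N_1\subset N_1\natural N_1$ of the right summand is mild.*

*Proof.* Attaching a handle of index at least $3$ to a simply connected $X$ is mild. Indeed, restriction to the handle gives a fiber sequence
$$\mathrm{Diff}_\partial(X\natural N_n)\to\mathrm{Diff}_\partial(X'\natural N_n)\to\mathrm{Emb}_\partial(D^k\times D^{d-k},X'\natural N_n),$$
where $D^k$ is the cocore. Its base is good by Lemma 5.1.

Since $N$ is simply connected and $d\ge5$, handle trading shows that $N_1$ is obtained from a cube by attaching handles of index at least $2$. We attach them away from the two end faces. Let $K$ be the union of the cube and the $2$-handles. Then $K\subset N_1$ and $K\natural K\subset N_1\natural N_1$ are mild. It remains to show that $K\subset K\natural K$ is mild.

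The manifold $K$ is a boundary connected sum of $D^{d-2}$-bundles over $S^2$. For each of them, choose a section of the sphere bundle in the left copy of $K$, and take the antipodal section in the right copy. The normal bundles of these two spheres in the boundary are classified by opposite elements of $\pi_1SO(d-3)$.

Tubing each pair together gives disjoint $2$-spheres in $\partial(K\natural K)$ with trivial normal bundles. Each meets the belt sphere of its own left $2$-handle once, and misses those of the other left $2$-handles. Attach $3$-handles along these spheres to get $K'$. They cancel the left $2$-handles, so $K'$ is $K$ with a collar added.

Thus $K\subset K'$ and $K\natural K\subset K'$ are both mild. Hence so is $K\subset K\natural K$. ∎

*Proof of Theorem 1.3.* Let $A_n=\pi_kB\mathrm{Diff}_\partial(N_n)$. By Lemma 5.2, the map of FI-modules $A_S\to A_{*\sqcup S}$ has finitely generated kernel and cokernel.

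Every non-bijective injection acts by zero on the kernel, so the kernel vanishes for large $|S|$. The statement about the cokernel shows that, for large $n$, the group $A_n$ is spanned by the images of the $A_S$ with $S\subsetneq[n]$. Choose $m$ so that $A_n\to A_{n+1}$ is injective, with cokernel a finitely generated abelian group, for all $n\ge m-1$.

A transposition $\tau\in S_{m+1}$ fixes a copy of $A_{m-1}$ in $A_{m+1}$. So $(1-\tau)A_{m+1}$ is a finitely generated abelian group. Let $C\subset A_m$ consist of the elements whose image in $A_{m+1}$ is $S_{m+1}$-invariant. Then $A_m/C$ is finitely generated.

In $A_n$, the elements of $C$ are fixed by $S_{m+1}$ and by the permutations of $[n]\smallsetminus[m]$, hence by $S_n$. So $C$ is a constant submodule. The group $G_n$ acts trivially on it, because in $A_{n+m}$ its elements come from the last $m$ summands. The quotient $A/C$ is generated in bounded degree and has finitely generated values. It is therefore finitely generated.

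If $d$ is even, then $\pi_kB\mathrm{Diff}(N^{\#m})$ is finitely generated [BKK, Theorem A]. The map $B\mathrm{Diff}_\partial(N_m)\to B\mathrm{Diff}^+(N^{\#m})$ has the oriented frame bundle as its fiber. So $A_m$ is finitely generated, and hence so is $C$. ∎

**(iii) The Torelli group.** Let $\mathcal T_n\lhd G_n$ consist of the classes that induce a map of $\widetilde C_*(N_n;\mathbb Z)$ chain homotopic to the identity. Chain homotopy classes of endomorphisms form a finitely generated abelian group, whose rationalization embeds in $\mathrm{End}(V^n)$. So $G_n/\mathcal T_n\to\overline G_n$ has finite kernel. It is injective if $H_*(N;\mathbb Z)$ is torsion-free.

**Lemma 5.3.** *The FI-group $\mathcal T$ is FI-polycyclic.*

*Proof.* By Cerf's theorem [Ce], the kernel of $G_n\to\pi_0\mathrm{hAut}_\partial(N_n)$ is a quotient of the structure group $\mathcal S_\partial(N_n\times I)$. Surgery gives an exact sequence of groups
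$$L_{d+2}(\mathbb Z)\to\mathcal S_\partial(N_n\times I)\to[\Sigma(N_n/\partial),G/O]_*,$$
natural for extension by the identity. The first term is constant and cyclic. The last has a finite filtration by subquotients of
$$H^j(N_n,\partial;\pi_{j+1}(G/O))\cong H_{d-j}(N_n;\pi_{j+1}(G/O)),$$
which are finitely generated FI-modules. So the kernel is FI-polycyclic.

Let $p_j\colon N_n\to P_jN_n$ be the Postnikov truncations. Let $\mathcal T_n^j\le\mathcal T_n$ be the subgroup of classes $f$ with $p_jf\simeq p_j$ rel $\partial$. These form FI-subgroups. We have $\mathcal T^1=\mathcal T$, and $\mathcal T^d$ is the kernel just treated.

The fibration $P_jN_n\to P_{j-1}N_n$ is principal. So the group $D_n=H^j(N_n,\partial;\pi_jN_n)$ acts on the homotopy classes rel $\partial$ of maps $N_n\to P_jN_n$. It acts transitively on those lying over $[p_{j-1}]$. For $f\in\mathcal T^{j-1}_n$, write $[p_jf]=a_f\cdot[p_j]$, with $a_f\in D_n/\mathrm{Stab}[p_j]$.

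Every $g\in\mathcal T_n^{j-1}$ acts trivially on $H^j(N_n,\partial;-)$ with any coefficients. Hence
$$[p_jfg]=a_f\cdot[p_jg]=(a_f+a_g)\cdot[p_j].$$
So $f\mapsto a_f$ is a homomorphism with kernel $\mathcal T_n^j$. It is natural for extension by the identity, which on $D_n$ is extension by zero combined with the map on $\pi_j$.

The FI-module $\pi_jN_n$ is finitely generated, by the proof of Lemma 5.1. Therefore so is $D_n\cong H_{d-j}(N_n;\pi_jN_n)$, and so is each $\mathcal T^{j-1}/\mathcal T^j$. ∎

### 5.2 The proof of the main theorem

Let $Y_n\to Y_{n+1}$ be maps of pointed connected spaces that induce $G_n\to G_{n+1}$ on $\pi_1$. Call $Y$ *$R$-stable* if, for every $i$ and every finitely generated coefficient system $W$ over $R$, the map $H_i(Y_n;W_n)\to H_i(Y_{n+1};W_{n+1})$ is bijective for large $n$. We argue by induction over the Postnikov tower, starting from the following case.

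**Lemma 5.4.** *The sequence $BG_n$ is $\mathbb Q$-stable.*

*Proof.* The FI-group $G$ is an iterated extension of $\mathcal T$, a finite FI-group, and $\overline G$. These are tame over $\mathbb Q$, by Lemmas 5.3 and 2.2, Proposition 3.1 and Theorem 4.7. So $H_i(G;W)$ is finitely generated.

For a coefficient system, $S_n$ acts on the pair $(G_n,W_n)$ through elements of $G_n$. It therefore acts trivially on homology. Apply Proposition 2.1(b). ∎

**Lemma 5.5.** *Let $R=\mathbb Z$ or $\mathbb Q$. If $BG_n$ is $R$-stable, then so is $B\mathrm{Diff}_\partial(N_n)$.*

*Proof.* Homology in degree $i$ depends only on a finite Postnikov stage, so it suffices to treat the stages $P_k$. The first is $P_1=BG_n$. For $k\ge2$, factor $P_k\to P_{k-1}$ through the space obtained from $P_k$ by killing the subgroup $C\subset\pi_k$ of Theorem 1.3 and truncating again.

We are reduced to compatible fibrations $K(A_n,k)\to Y_n'\to Y_n$, where $Y$ is $R$-stable. Here $A$ is either a finitely generated coefficient system over $\mathbb Z$, or constant with trivial action. The Serre spectral sequence has
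$$E^2_{pq}(n)=H_p\big(Y_n;H_q(K(A_n,k);W_n)\big).$$
By the comparison theorem, it suffices to show that each $E^2_{pq}(n)$ stabilizes.

In the first case, $H_q(K(A,k);W)$ is a finitely generated coefficient system by Lemma 2.2(e). So the stability of $Y$ applies.

In the second case, the $\mathbb Z$-torsion of $W$ has bounded exponent, by Proposition 2.1(a). By the five lemma we may assume that the $W_n$ are free over a fixed ring $R'\in\{\mathbb Z,\mathbb Q,\mathbb F_p\}$. Then
$$H_q(K(A,k);W_n)=H_q(K(A,k);R')\otimes_{R'}W_n,$$
where the first factor is constant with trivial action. The universal coefficient theorem and the stability of $Y$ finish the proof. ∎

**Theorem 1.1.** *For every closed simply connected $N$ of dimension $d\ge5$, the sequence $B\mathrm{Diff}_\partial(N_n)$ is $\mathbb Q$-stable.*

*Proof.* Combine Lemmas 5.4 and 5.5. ∎

### 5.3 Integral stability for products of spheres and projective spaces

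*Proof of Theorem 1.2.* By Lemma 5.5 it suffices to show that $BG_n$ is $\mathbb Z$-stable. The homology of $N$ is torsion-free, so $G_n/\mathcal T_n=\overline G_n$. Examples 3.2 and 3.3, together with Lemma 5.3, give extensions
$$1\to J_n\to G_n\to Q_n\to1.$$
Here $J$ is FI-polycyclic, and $Q_n$ is $GL_n(\mathbb Z)$ or $S_n$ respectively.

Let $W$ be a finitely generated coefficient system. By Lemma 2.2(d), $W'=H_q(J;W)$ is a coefficient system for the groups $Q_n$ that is finitely generated as an FI-module.

Such a system has finite degree in the sense of [RW]. Indeed, the kernel of $W'_S\to W'_{*\sqcup S}$ vanishes for large $|S|$. If $W'$ is generated in degree at most $r$, then the cokernel is generated in degree at most $r-1$, and we can induct on $r$.

The homology of $S_n$, and that of $GL_n(\mathbb Z)$, stabilizes with any coefficient system of finite degree [RW, Theorems 5.1 and 5.11]. Hence each term $H_p(Q_n;H_q(J_n;W_n))$ of the Hochschild–Serre spectral sequence stabilizes. So does $H_i(G_n;W_n)$. ∎
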